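\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\specrad}{specrad}
\DeclareMathOperator{\htop}{h_{\rm top}}
\DeclareMathOperator{\inte}{int}

\title{Entropy-minimizing diffeomorphisms in the mapping classes\\ of highly connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The entropy of a smooth diffeomorphism is at least the logarithm of its spectral radius on homology. We prove that on a closed $4$-connected manifold of dimension at least $200$ this bound, whenever it is positive, is attained in every mapping class. No power is taken, and no condition is imposed on the leading eigenvalues. In particular the bound is attained in classes where no Smale diffeomorphism attains it.
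\end{abstract}

\section{Introduction}

Let $M$ be a closed manifold and let $f\in\Diff(M)$.\footnote{All manifolds, diffeomorphisms and isotopies are $C^\infty$.} Write $\rho_k(f)$ for the spectral radius of $f_*$ on $H_k(M;\Rb)$, and put $\rho(f)=\max_k\rho_k(f)$. Yomdin \cite{Y} proved that every diffeomorphism $g$ homotopic to $f$ satisfies
\begin{equation}\label{eq:yomdin}
\htop(g)\geq\log\rho(f).
\end{equation}
The question whether this bound is attained when $M$ is simply connected goes back to Shub--Sullivan \cite{SS} and Shub \cite[\S4.2]{Sh}. Farb and Looijenga \cite[Question 1.4]{FL} ask, more generally, whether an isotopy class must contain an entropy minimizer. Our main result answers both questions for a large class of manifolds.

\begin{theorem}\label{theorem:main}
Let $M$ be a closed, simply connected manifold of dimension $d\geq200$, and let $f\in\Diff(M)$ have $\rho(f)>1$. Suppose that
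\begin{equation}\label{eq:hyp}
\rho_k(f)<\rho(f)\quad\text{for }k\in\{2,3,4,d-4,d-3,d-2\}.
\end{equation}
Then $f$ is isotopic to a diffeomorphism $g$ with
\[\htop(g)=\log\rho(f).\]
In particular $g$ minimizes entropy in its homotopy class.
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item Condition \eqref{eq:hyp} follows from $\rho(f)>1$ whenever the Betti numbers $b_2,b_3,b_4$ are at most $1$. So the theorem covers every mapping class with $\rho(f)>1$ on a $4$-connected manifold of dimension at least $200$. The same is true on a smooth complex projective complete intersection of complex dimension at least $100$.

\item Suppose that $f_*$ has an eigenvalue $\lambda$ of modulus $\rho(f)$ such that $\lambda/|\lambda|$ is not a root of unity. Wang and Wilkinson \cite[Theorem 1.2]{WW1} proved that no power of $f$ is then isotopic to a Smale diffeomorphism attaining \eqref{eq:yomdin}. On projective hypersurfaces they also exclude Axiom A diffeomorphisms. Theorem \ref{theorem:main} applies to these classes too, so their obstruction does not extend to general diffeomorphisms.

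\item We prove nothing when $\rho(f)=1$ or when \eqref{eq:hyp} fails. In particular we do not decide the conjecture of \cite{FL} on the K3 manifold. We have not tried to optimize the number $200$.
\end{enumerate}
\end{remarks}

The construction starts from the fitted diffeomorphisms of Shub and Sullivan. Their entropy can be too large, because sheets of opposite sign cancel in homology but are counted separately by entropy. We confine the excess to horseshoes that are each described by a polynomial $w(t)=\det(1-tA)$. We then multiply $w$ by infinitely many factors $1\mp2^it^n$ so that the partial products tend to $1$. Each factor describes a horseshoe of entropy at most $\log\rho(f)$, and the partial products describe horseshoes with longer and longer loops.

We realize the partial products by attractors along a path of maps that converges in the $C^\infty$ topology. Convergence is possible for two reasons. A long loop leaves time to amplify a very small perturbation to unit size. The exponentially large multiplicities are supplied by one fixed auxiliary flow, whose speed is limited so that it contributes entropy $\log\rho(f)$ in the limit. Finally we let the parameter of the path drift slowly. The attractors then become wandering, and only the factors and the limit remain recurrent.

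\para{Relation with other work.}
Exact minimizers are known for automorphisms of K\"ahler manifolds \cite{Gr}, in every class on $S^3\times S^3$ \cite{Fr}, and in certain classes on the K3 manifold \cite{FL,WW2} and on rational surfaces \cite{WW3}. The closest result is in \cite{WW1}. For simply connected manifolds of dimension at least $6$, Wang and Wilkinson show that the bound is approached after passing to powers of $f$. They show that it is attained for suitable powers when the leading phases are roots of unity, and for $f$ itself when one eigenvalue strongly dominates the others. In \cite[\S1.5]{WW2} they ask for obstructions to attainment by arbitrary diffeomorphisms in the Kummer classes. Theorem \ref{theorem:main} shows that such an obstruction cannot come from the eigenvalues alone.

Several of our tools are borrowed. The reduction to block triangular chain maps follows \cite{SS} and \cite[\S3]{WW1}. The infinite product is a variant of the factorization of a power series in Witt coordinates. Continuation of attractors is due to Conley \cite{C}. Small perturbations that are amplified during a long excursion appear in Misiurewicz's examples \cite{Mi}. Clocked copying by an ordinary differential equation is a device of Branicky \cite{Br}.

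\section{Reduction to a local model}

Fix $\rho>1$ and put $\alpha=\log_2\rho$. A \emph{trapping region} is a compact set that is mapped into its interior. For a matrix $A$, we write $|A|$ for the matrix of absolute values of its entries.

\subsection{An infinite product}

Call $p\in\Zb[t]$ \emph{tame} if $p(0)=1$, $p\ne1$, and $p$ has no zero in $|t|<1/\rho$. Put $\|\sum a_mt^m\|=\sum|a_m|\rho^{-m}$. A \emph{letter} is a monomial $\pm2^it^m$ with $i\geq0$ and $m\geq1$. We call $m$ its \emph{delay}. A \emph{word} is a finite list of letters.

\begin{lemma}\label{lemma:product}
Let $p$ be tame. There are a constant $C$ and, for each $n\geq1$, a word whose letters have delay $n$, with the following properties. Let $U_n$ be the product of $1-c$ over the letters $c$ of the $n$th word, and put $w_n=pU_1\cdots U_{n-1}$.
\begin{enumerate}
\item $w_n\equiv1\pmod{t^n}$.
\item The $n$th word has at most $Cn$ letters, and each satisfies $2^i\leq\rho^n\min(1,C/n)$.
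\item The product of $w_n$ with any subset of the factors of $U_n$ has degree at most $Cn^3$ and norm at most $Cn^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_n\rho^n$ be the coefficient of $t^n$ in $w_n$. We choose letters of one sign with sum $g_n\rho^nt^n$, which gives (1). Fix $n_0$ with $\rho^{n_0}\geq3$. For $n<n_0$ use the letters $\pm t^n$. Then $w_{n_0}$ is tame; let $b$ be its degree. For $n\geq n_0$ use as many copies as possible of the largest power of $2$ not exceeding $\rho^n/3$, and then the binary digits of the remainder.

We claim that $|g_n|\leq2b/n$ for $n\geq n_0$. The coefficient of $t^n$ in $\log w_{n+1}$ is zero. Divide its contributions by $\rho^n$. That of $w_{n_0}$ has modulus at most $b/n$, and that of $U_n$ is $-g_n$. That of $U_l$, for a proper divisor $l\geq n_0$ of $n$, has modulus at most $(l/n)|g_l|3^{1-n/l}$. By induction,
\[|g_n|\leq\frac bn+\frac{2b}n\sum_{q\geq2}3^{1-q}=\frac{2b}n.\]
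This gives (2) and the bound on the degree. The norm is submultiplicative, so the norms in (3) are at most $\|w_{n_0}\|\exp\sum_{n_0\leq l\leq n}|g_l|$.
\end{proof}

If $w(0)=1$, the \emph{binary word} of $w$ consists of the letters in the binary expansions of the coefficients of $1-w$. Write these letters as $\beta_\nu t^{m_\nu}$. The \emph{tower matrix} $A_w$ acts on the free abelian group with basis $e_{\nu,l}$, $0\leq l<m_\nu$, by
\[e_{\nu,l}\mapsto e_{\nu,l+1}\quad(l<m_\nu-1),\qquad e_{\nu,m_\nu-1}\mapsto\beta_\nu\sum_{\nu'}e_{\nu',0}.\]
Put $\tilde w(x)=x^{\deg w}w(1/x)$, and let $x$ act as $A_w$. The element $\sum_\nu e_{\nu,0}$ generates a submodule isomorphic to $\Zb[x]/(\tilde w)$, and $x$ is nilpotent on the quotient.

The following local model is constructed in \S\ref{section:construction} and \S\ref{section:entropy}.

\begin{theorem}\label{theorem:model}
Let $p$ be tame, let $n$ be sufficiently large, and put $A=A_{w_n}$. There are a compact convex domain $N\subset\Rb^{36}$, a smooth embedding $G:N\to\inte N$, and a connected trapping submanifold $V\subset N$ of codimension zero, with the following properties.
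\begin{enumerate}
\item Every ergodic measure of $G$ that is not carried by $V$ has entropy at most $\log\rho$.
\item There is a map $a:V\to\bigvee S^3$ with $aG\simeq Aa$, where $A$ also denotes the self-map of the wedge with this matrix. It induces an isomorphism between the direct limits of reduced homology under $G$ and under $A$.
\end{enumerate}
\end{theorem}

\subsection{The chain complex}

We use the realization theorem of Shub and Sullivan \cite{SS} in the following form; see also \cite[\S2]{WW1}.

\begin{theorem}[Shub--Sullivan]\label{theorem:SS}
Let $M$ be closed and simply connected, of dimension $d\geq6$, and let $f\in\Diff(M)$. Let $C_*$ be a finite based free complex with $C_0=C_d=\Zb$ and $C_1=C_{d-1}=0$. Let $F$ be a chain endomorphism that corresponds to $f_\#$, up to chain homotopy, under a chain equivalence $C_*\to C_*(M)$. Then $C_*$ is the complex of a handle decomposition, and $f$ is isotopic to a Smale diffeomorphism fitted to it, with chain map $F$ and geometric intersection matrices $|F_k|$.
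\end{theorem}

Here \emph{fitted} implies two things. The unions of the handles of index at most $k$ are trapping regions. For $k$-handles $h$ and $h'$, each component of $h\cap g^{-1}(h')$ is a product subhandle that is stretched once across $h'$. If $F_k$ is block triangular, the filtration can be refined according to the blocks. The invariant set belonging to a diagonal block $A$ has entropy $\log\max(1,\specrad|A|)$.

Now let $M$ and $f$ be as in Theorem \ref{theorem:main}, and take $\rho=\rho(f)$. We regard a complex with an endomorphism as a complex of $\Zb[x]$-modules. Call it \emph{good} if it is isomorphic, in the derived category of $\Zb[x]$, to a finite $\Zb$-free complex in degrees $2,\dots,d-2$ on which $x$ is block triangular, with diagonal blocks of the following types:
\begin{itemize}
\item[(E)] matrices $A$ with $\specrad|A|\leq\rho$;
\item[(T)] tower matrices as in Theorem \ref{theorem:model}, in a degree $k$ with $5\leq k\leq d/2+1$;
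\item[(T$^*$)] transposes of such matrices, in a degree $k$ with $d/2-1\leq k\leq d-5$.
\end{itemize}

An extension of good complexes is good. Indeed, a morphism in the derived category between $\Zb$-free complexes is given by a $\Zb$-linear chain map together with a homotopy between its two composites with $x$. Its cone is the direct sum of the underlying groups, and $x$ acts on it by a block triangular matrix with the given diagonal blocks.

Write $H[k]$ for a module $H$ placed in degree $k$. An exact sequence $0\to K\to P\to H\to0$ makes $H[k]$ an extension of $P[k]$ and $K[k+1]$. It also makes $K[k]$ an extension of $H[k-1]$ and $P[k]$.

\begin{proposition}\label{prop:good}
For $2\leq k\leq d-2$, the complex $H_k(M;\Zb)[k]$ is good.
\end{proposition}

\begin{proof}
All modules below are finitely generated over $\Zb$.

(a) A module on which $x$ is nilpotent is filtered by copies of $\Zb$ and $\Zb/\ell$ with $x=0$. It is therefore good in each degree from $2$ to $d-3$.

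(b) Let $q$ be monic and nonconstant, with $q(0)\neq0$ and with roots of modulus at most $\rho$. We show that $\Zb[x]/(q)$ is good in each degree $k$ with $5\leq k\leq d/2+1$. Write $q=\tilde p$ with $p$ tame, and take $w=w_n$ for large $n$. By (a) and the description of $A_w$, the module $\Zb[x]/(\tilde w)$ is good in degree $k$. It maps onto $\Zb[x]/(q)$. The kernel is filtered by modules $\Zb[x]/(x^m\mp2^i)$ with $2^i\leq\rho^m$, and these are of type (E).

(c) Let $H=\Zb[x]/(\ell,\bar q)$ be a finite field in which $x\neq0$. Let $q^*\in\mathbb F_\ell[t]$ be the reverse of $\bar q$, with constant term $1$. For large $n$ choose integers $0\leq a_m<\ell$ such that
\[U=\prod_{m<n}(1-t^m)^{a_m}\equiv q^*\pmod{\ell,\ t^n}.\]
Change the coefficients of $U$ in degrees at least $n$, each by less than $\ell$, to obtain a polynomial $v\equiv q^*\pmod\ell$. On $|t|\leq1/\rho$, the modulus of $U$ has a positive lower bound independent of $n$, while $v-U=O(\rho^{-n})$. So $v$ is tame for large $n$. The cokernel of multiplication by $\ell$ on $\Zb[x]/(\tilde v)$ is the direct sum of $H$ and a nilpotent module. By (a) and (b), $H[k]$ is good for $5\leq k\leq d/2$.

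(d) Any module with spectral radius at most $\rho$ has a filtration with quotients $\Zb[x]/\mathfrak p$, with $\mathfrak p$ prime. Each quotient is covered by (a), (b) or (c). So the module is good in each degree $k$ with $5\leq k\leq d/2$.

(e) Let $H$ have spectral radius less than $\rho$, and choose generators $h_1,\dots,h_r$ over $\Zb$. For large $n$ we can write $x^nh_i=\sum_ja_{ji}h_j$ with $\sum_j|a_{ji}|<\rho^n$. The free abelian group $P$ on the symbols $x^lh_i$, $0\leq l<n$, is then a module with $\specrad|x|<\rho$, and it maps onto $H$. The kernel again has spectral radius less than $\rho$. Applying this at most three times and then using (d), we see that $H[k]$ is good for $k=2,3,4$.

This proves the proposition for $k\leq d/2$. Goodness is preserved by the duality $C_k\mapsto\operatorname{Hom}(C_{d-k},\Zb)$. For $k>d/2$, this duality takes the free part of $H_k$ to a module in degree $d-k$ with the same eigenvalues. It takes the torsion of $H_k$ to a finite module in degree $d-k-1$. The latter degree is at least $2$, because $H_{d-2}(M;\Zb)$ is free. So (d), (e) and \eqref{eq:hyp} apply to the duals.
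\end{proof}

\subsection{Inserting the local model}

\begin{proposition}\label{prop:insert}
Let $d\geq200$ and $5\leq k\leq d/2+1$. Let $M'\subset M''$ be trapping regions for $g\in\Diff(M)$. Assume that $M'$ is a simply connected handlebody with handles of index at most $k$. Assume that $M''$ is obtained from it by attaching $k$-handles on which $g$ is fitted with matrix $\pm A$, with $A$ as in Theorem \ref{theorem:model}.

Then we can compose $g$ with an isotopy supported in $\inte M''$ so that every ergodic measure in $M''$ is either one of the original measures in $M'$ or has entropy at most $\log\rho$. The map $g$ can be kept unchanged on any given compact subset of $\inte M'$.
\end{proposition}

\begin{proof}
\emph{Step 1 (Splitting off expanding coordinates).} Put $c=k-4\geq1$. Write each handle as $D^4\times D^c\times D^{d-k}$, with coordinates $(x,u,v)$. By the disc theorem we may assume that the subhandles have the form $\Delta\times\frac12D^c\times D^{d-k}$, with disjoint discs $\Delta\subset D^4$, and that near them
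\begin{equation}\label{eq:product}
g(x,u,v)=(g_0(x,v),2Ju).
\end{equation}
Here $J$ is a fixed isometry, chosen so that the signed matrix of $g_0$ is $A$. In each $D^4$ join the discs $\Delta$ by thin bands to form a single disc $D$.

Continue each slice $D^4\times0\times D^{d-k}$ a little into $M'$. Its boundary $3$-sphere bounds in the attaching sphere of the handle, so we can cap it with a $4$-disc in $M'$. The frame $\partial/\partial u$ extends to a normal $c$-frame along the cap, because the relevant Stiefel manifold is $4$-connected. Thickening the caps in the remaining directions gives disjoint framed submanifolds of codimension $c$. Join them by ambient boundary connected sums along arcs in $\partial M''$, whose endpoints lie on the bands and on the sets $\partial D\times0\times\partial D^{d-k}$.

The result is a framed submanifold $W=W_0\cup B$. Here $W_0$ is the boundary connected sum of the pieces $D\times0\times D^{d-k}$, and $B$ is the closure of the rest. Both are contractible, and $\partial_-W_0:=W_0\cap B$ is homotopy equivalent to a wedge of $3$-spheres. A tubular neighborhood $W\times\epsilon D^c$ extends the coordinate $u$.

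The part of $W_0$ outside the subhandles consists of the bands and the connecting tubes. It is a thickened $1$-complex, and $g$ maps it into $M'$. Since $M'$ is simply connected, an isotopy in $M'$ moves the image of this $1$-complex into $B$. It can be chosen to match the normal $c$-frames, again by the connectivity of the Stiefel manifold. By uniqueness of tubular neighborhoods, and after decreasing $\epsilon$, formula \eqref{eq:product} holds near $W_0\times\frac\epsilon2D^c$ for an embedding
\[g_0:W_0\to\inte W,\qquad g_0(\partial_-W_0)\subset\inte B.\]
It induces $A$ on $H_4(W,B)$.

The manifold $M''$ has a $k$-dimensional spine. By general position, we can keep the caps and the trace of the isotopy off $g(M'')$, except where they meet it by construction. We also keep the trace off the connecting tubes. No invariant orbit in $M''$ is then affected. Moreover, a point of $M''$ that is mapped into $W\times\epsilon D^c$ either lies in $W_0\times\frac\epsilon2D^c$ or is mapped into $Y\times\epsilon D^c$. Here $Y\subset B$ is a thin neighborhood of a $4$-complex, which contains the continuation of the image sheets beyond $g_0(\partial_-W_0)$.

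Now consider any isotopy of $g_0$, fixed near $\partial_-W_0$, that does not move across $Y$. Extend it to an ambient isotopy of $W$. Apply this in the slices $W\times\{u\}$, in full for $|u|\leq\epsilon/2$, and cut it off before $|u|=\epsilon$. The complement of $W_0\times\frac\epsilon2D^c$ in $M''$ remains forward invariant, and the dynamics on it is unchanged. Since $u$ is expanded, every other invariant orbit lies in $W_0\times0$. So it suffices to isotope $g_0$ in this way until its invariant set in $W_0$ has entropy at most $\log\rho$. Note that $\dim W>100$.

\emph{Step 2 (Inserting $G$).} Put $N_0=N\smallsetminus\inte V$. Since $W_0$ is contractible, the map $a$ extends to a map of pairs $\iota:(N,V)\to(W_0,\partial_-W_0)$. By general position we may assume that $\iota$ embeds $N_0$. The induced map $N/V\to W/B$ is the suspension of $a$. A self-map of a wedge of $4$-spheres is determined up to homotopy by its matrix, so $\iota G$ and $g_0\iota$ are homotopic as maps $N/V\to W/B$.

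Since $B$ is contractible, $g_0\iota|_{N_0}$ is homotopic, relative to the frontier of $N_0$, to a map that equals $\iota G$ wherever $G$ has values in $N_0$, and that has values in $B$ elsewhere. By general position we replace this homotopy by an isotopy that avoids $Y$, and we extend it to an isotopy of $g_0$. We then make $g_0$ linear and contracting on the fibers of a tubular neighborhood of $\iota(N_0)$.

Let $W_1$ be the union of this neighborhood and a collar of $\partial_-W_0$. Then $g_0(W_1)\subset\inte(W_1\cup B)$. The invariant set in $W_1$ is a copy of the invariant set of $G$ in $N_0$, so its entropy is at most $\log\rho$.

\emph{Step 3 (Making the rest transient).} The space $W_1$ is homotopy equivalent to the mapping cone of $a$, so it is simply connected. By Theorem \ref{theorem:model}(2), the map $g_0$ acts nilpotently on
\[H_*(W_0,W_1)=H_*(W,W_1\cup B).\]
In the lowest degree in which this group is nonzero, choose a nonzero class in the kernel of the action. By the Hurewicz theorem and general position, it is represented by an embedded disc in $W_0$, and the image of this disc can be isotoped into $W_1\cup B$ without changing $g_0$ on $W_1$. Add a thin neighborhood of the disc to $W_1$. The new handle is mapped into the old $W_1\cup B$. So the invariant set is unchanged, and the action on relative homology remains nilpotent.

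Finitely many such steps kill the homology in each degree in turn. The pair originally had cells of dimension at most $37$. Once we reach degree $38$, the remaining homology is free. There we choose primitive classes, so that no further homology is created. We end with $H_*(W_0,W_1)=0$.

By the $h$-cobordism theorem, $W_0$ is now $W_1$ with a collar attached. Precompose $g_0$ with a compression of $W_0$ into $W_1$ that is the identity outside a neighborhood of this collar. The invariant set in $W_0$ is then the invariant set in $W_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}, assuming Theorem \ref{theorem:model}]
The chain complex of $M$ is an iterated extension of its homology modules. By Proposition \ref{prop:good}, we can apply Theorem \ref{theorem:SS} to a chain map whose diagonal blocks, apart from those in degrees $0$ and $d$, have types (E), (T) and (T$^*$). Add collars so that each level of the refined filtration lies in the interior of the next.

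Apply Proposition \ref{prop:insert} to each block of type (T). For a block of type (T$^*$), apply it to the inverse map and the dual handles, on which the matrix is a tower matrix up to sign. Each modification preserves the filtration and leaves the other blocks unchanged. Every ergodic measure of the resulting diffeomorphism $g$ has entropy at most $\log\rho$. The variational principle and \eqref{eq:yomdin} give $\htop(g)=\log\rho$.
\end{proof}

\section{Constructing the path of maps}\label{section:construction}

Fix a tame polynomial $p$. We construct embeddings $F_\sigma:P\to\inte P$ of a compact convex domain $P\subset\Rb^{35}$, for all large real $\sigma$. For $\sigma\in[n,n+1]$, the attractor of $F_\sigma$ will pass from the binary word of $w_n$ to that of $w_{n+1}$. Put
\[\eta=e^{-\sigma^{1/4}},\qquad\delta=e^{-\sigma^{1/3}}.\]
A quantity is \emph{negligible} if it is $O(e^{-c\sqrt n})$ for some $c>0$. Data are \emph{polynomial} if, for every $r$, their $C^r$ norms in all variables, including $\sigma$, are at most $n^{C(r)}$. Constants may depend on $p$ but not on $n$, and $n$ is always assumed large.

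\subsection{The vector field}

\para{The host.}
Choose a covering $h:S^1\to S^1$ of degree $2$, and small closed arcs $I\subset\inte I^+$ centered at $1$, with $h(I)\subset\inte I$. Consider the tube
\[\{\zeta=(\zeta_1,v,\phi)\in\Cb\times\Rb^3\times\Rb:\ \bigl||\zeta_1|-1\bigr|,\ |v|,\ |\phi|\leq1/4\},\]
and put $z=\zeta_1/|\zeta_1|$ on it. The slice $\phi=0$ is a solid torus. It has a self-embedding of solenoid type that covers $h$, contracts the fibers, and is isotopic to the inclusion in $\Rb^5$. Suspending it gives a vector field $H$ on $\Rb^6$, equal to $\partial/\partial\phi$ on the tube, whose time-one map restricts to this embedding. We call one unit of $H$-time a \emph{turn}. On the forward orbit of the tube, $H$ has entropy $\log2$.

Let $H'$ be a second vector field. On the tube it contracts $|\zeta_1|-1$, $v$ and $\phi$ linearly to zero, and it moves $z$ by the north--south flow with sink $1$.

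\para{The windows.}
Write points of the unit circle as $e^{2\pi i\vartheta}$. Choose bump functions $g_w,g_a,g_c,g_l$ with disjoint supports, in this order, in $0.1<\vartheta<0.4$. Each equals $1$ on some arc. Their supports are the \emph{write}, \emph{amplify}, \emph{copy} and \emph{lock} windows. Let $g_h$ equal $1$ on $[0.1,0.4]$ and have support in $(0,0.45)$. Let $b$ equal $1$ on $[0.6,0.9]$ and have as support an arc in $(0.5,1)$. All these functions take values in $[0,1]$. Extend them smoothly to $\Cb$ so that near the circle they depend only on $\vartheta$. The \emph{section} is $\vartheta_*=0.47$.

\para{The equations.}
The coordinates are as follows:
\begin{itemize}
\item two \emph{clocks} $\theta_1,\theta_2\in\Cb$, and the \emph{host} $\zeta\in\Rb^6$;
\item the \emph{memory} $\xi=(y,\hat y,\omega_1,\omega_2,\tau_1,\tau_2,e)\in\Rb^9$, where $y,\hat y\in\Rb^2$;
\item the \emph{register} $R=(u,r,Z,\kappa_1,\kappa_2)\in\Rb\times\Rb^9\times\Cb\times\Rb\times\Rb$;
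\item two \emph{modes} $\omega_0,\mu\in[0,1]$.
\end{itemize}
Put $\bar\theta=(1-\mu)\theta_1+\mu\theta_2$, and put $\Gamma_j=(1-\mu)g_j(\theta_1)+\mu g_j(\theta_2)$ for $j\in\{a,c,l,h\}$. Let $\chi_1$ be a cutoff that vanishes below $0.1$ and equals $1$ above $0.9$. The equations are
\begin{equation}\label{eq:field}
\begin{aligned}
\dot\theta_k&=2\pi i\bigl(\omega_0+(\omega_k-\omega_0)b(\theta_k)\bigr)\theta_k+(1-|\theta_k|^2)\theta_k+2\kappa_2\Gamma_l(\bar\theta-\theta_k),\\
\dot R&=\bigl(\Gamma_h-1+(1-u)\Gamma_a\bigr)R+\eta\,\mathcal W,\\
\dot\xi&=\Gamma_c\,(r-u\xi),\\
\dot\zeta&=\bigl(\tau_1b(\theta_1)+\tau_2b(\theta_2)\bigr)H+\chi_1(\kappa_1)\Gamma_c\bigl((Z,0,0)-\zeta\bigr)+\kappa_2\Gamma_lH'.
\end{aligned}
\end{equation}
The function $\mathcal W$ depends on $\sigma$, will be polynomial, and is specified below.

The coordinate $e$ is an exit flag. Replace $\dot e$ by $(1-\chi_2(e))\dot e+\chi_2(e)$, where the cutoff $\chi_2$ vanishes for $e\leq0.6$ and equals $1$ for $e\geq0.7$. Between $e=0.7$ and $e=0.8$, interpolate the whole field \eqref{eq:field} to the linear field that points at a fixed point with $e=2$, the \emph{sink}. Do the same far from the origin. Every point with $e\geq0.7$ then converges to the sink, and we call it \emph{absorbed}. While $e<0.7$, the flag has no influence on the other coordinates.

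The modes are attracted linearly, at rate $\eta$, to the values $\omega_0=\sigma^{-1/2}$ and $\mu=\mu(\sigma)$. Here $\mu(\sigma)$ is a polynomial function to be chosen. Outside $[0,1]^2$ we add a fixed inward field. An attractor in the invariant slice where the modes have these values is an attractor of the whole system, so we work in that slice. The field points inward on the boundary of a large convex domain $P$.

Let $\Phi^t$ be the flow. Define
\begin{equation}\label{eq:kick}
F_\sigma(x)=\Phi^{1+\mathsf k(x)}(x),\qquad\mathsf k=-\eta\,\kappa_2\,g_l(\bar\theta)\sin\bigl(2\pi\sqrt\sigma\,(\bar\vartheta-\vartheta_*)\bigr),
\end{equation}
where $\bar\vartheta$ is the angle of $\bar\theta$. The orbits of $F_\sigma$ lie on orbits of the flow. Every dependence on $\sigma$ is through $\eta$ times polynomial data. It follows that \emph{the family $F_\sigma$ extends smoothly to $1/\sigma=0$}, and that $F_\sigma$ is an embedding for large $\sigma$.

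\para{Timing.}
Suppose that $\omega_k=\omega$ and that the coupling term vanishes. Then clock $k$ makes one revolution in time
\[\int_0^1\frac{d\vartheta}{\omega_0(1-b)+\omega b}.\]
For $n\leq m\leq n^C$ there is a unique $\omega(m)\in[0.3/m,\omega_0]$ for which this time is $m$. The integral of $b(\theta_k)$ over the revolution is then at least $m-1/\omega_0$. So there is a unique value $\tau_k=\tau(m,i)$ for which the clock drives the host through $i$ turns. The functions $\omega(m)$ and $\tau(m,i)$ are polynomial. All letters that we use at level $n$ will satisfy
\begin{equation}\label{eq:range}
n\leq m\leq n^C,\qquad i\leq\alpha m+C\log n.
\end{equation}
For these letters,
\begin{equation}\label{eq:speed}
0\leq\tau(m,i)\leq\frac{i}{m-\sqrt\sigma}\leq\alpha+o(1).
\end{equation}

\subsection{Programs and their attractors}

Put $\square=[-1,1]^2$. A \emph{program} has boxes $Q_\nu\subset\inte Q'_\nu\subset Q'_\nu\subset\inte Q''_\nu$ in $\square$, where the $Q''_\nu$ are disjoint. Each box has an integer delay $m_\nu$ and an integer number of turns $i_\nu$, satisfying \eqref{eq:range}. Choose functions $\omega(y)$ and $\tau(y)$ that equal $\omega(m_\nu)$ and $\tau(m_\nu,i_\nu)$ on $Q''_\nu$, and that take values in the convex hulls of such numbers elsewhere. Put
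\[\operatorname{enc}(y)=(y,y,\omega(y),\omega(y),\tau(y),0).\]
A program also has bounded output functions $Y,Z,E,\kappa_1$ of $(y,z)$, with $0\leq\kappa_1\leq1$. We run it with $\mu=0$ and with
\[\mathcal W=g_w(\theta_1)\cdot(1,\mathsf w),\qquad\mathsf w=\bigl((\operatorname{enc}(Y),E),\,Z,\,\kappa_1,\,1\bigr),\]
cut off where $\zeta$ is near the boundary of the tube or outside it. We require that all data be polynomial and that:
\begin{itemize}
\item[(A1)] $E=1$ if $y\notin\bigcup Q_\nu$ or $z\in I$;
\item[(A2)] if $E\leq0.9$, then $Y\in\bigcup Q'_\nu$ and $0.9\leq|Z|\leq1.1$;
\item[(A3)] if $0.1\leq E\leq0.9$, then $Y\notin\bigcup Q_\nu$ or $Z/|Z|\in I^+$;
\item[(A4)] $Z=z$ wherever $\kappa_1\neq1$.
\end{itemize}

Let $\chi$ be a cutoff equal to $1$ near $\bigcup Q_\nu$ and supported in $\bigcup\inte Q'_\nu$. Let $\chi_I$ vanish on $I$ and equal $1$ near the closure of the complement of $I^+$. The \emph{standard program} of a word has one box for each letter $\pm2^{i_\nu}t^{m_\nu}$. On $Q_\nu$ its outputs are
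\[Y=A_\nu(y),\qquad Z=z,\qquad E=1-\chi(Y)\chi_I(z),\qquad\kappa_1=0.\]
Here $A_\nu:Q_\nu\to2\square$ is a diagonal affine bijection. It preserves the orientation of the second coordinate, and it preserves or reverses that of the first according to the sign of the letter. Outside the boxes, $E=1$.

Call an open set a \emph{trap} if every point of its closure has a positive iterate in it. A trap determines a basin and an attractor. For a given program, let $O$ be the union of a small ball around the sink and the set of points $\Phi^t(x)$, $|t|<1/10$, where $x$ satisfies the following conditions:
\begin{itemize}
\item $\bar\vartheta=\vartheta_*$, and both clocks are within $\delta$ of $e^{2\pi i\vartheta_*}$;
\item $y\in\bigcup\inte Q''_\nu$, and $|e|<0.15$, and the memory apart from $e$ is within $\delta$ of $\operatorname{enc}(y)$;
\item $\zeta$ is within $\delta$ of the unit circle in $\Cb\times0\times0$, and $|R|$ is less than a large constant.
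\end{itemize}
We call $t$ the \emph{offset}, and we call a revolution from the section to the section a \emph{pass}.

\begin{lemma}\label{lemma:trap}
The set $O$ is a trap for $F_\sigma$. A point of $\overline O$ with $y\in Q''_\nu$ is either eventually absorbed or returns to $O$ after $m_\nu$ steps.
\end{lemma}

\begin{proof}
First follow the flow. The pass takes time $m_\nu+O(n^C\delta)$, and during it the host makes $i_\nu+O(n^C\delta)$ turns. So when the write window is reached, the host is in the tube and is at rest up to an error $O(n^C\delta)$. By then $\Gamma_h$ has vanished for a time at least $n/2$, so $R=O(e^{-n/2})$. Each window lasts for a time comparable with $\sqrt n$.

In the write window $y$ and $z$ are constant. So $R$ becomes $a\cdot(1,\mathsf w)+O(e^{-n/2})$, with $\eta\leq a\leq\eta\sqrt\sigma$. In the amplify window all coordinates of $R$ are multiplied by a common factor, and $u$ obeys the logistic equation. Since $\log(1/\eta)=o(\sqrt n)$, the register becomes $(1,\mathsf w)$ up to a negligible error. It stays so until the end of the lock window.

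If $E>0.9$, the orbit is absorbed in the copy window. Otherwise suppose that it is not absorbed during this pass. The copy window brings the memory, apart from $e$, to $\operatorname{enc}(Y)$ up to a negligible error. By (A2) and (A4) it leaves the host in the tube, with $z=Z/|Z|$ up to a negligible error.

The lock window brings the host negligibly close to the unit circle, and it takes a neighborhood of $I^+$ into $\inte I$. It also brings $\theta_2$ negligibly close to $\theta_1$, from any bounded position. Indeed, the radial term in \eqref{eq:field} expands distances at rate at most $1$, the rotation term has small derivative, and the coupling contracts at rate $2$.

If $E<0.1$, the orbit now satisfies the conditions on $x$ above, with negligible errors in place of $\delta$. If $0.1\leq E\leq0.9$, then by (A3) either $z\in I$ or $y$ is negligibly close to the complement of $\bigcup Q_\nu$. The same analysis applies to the next pass. By (A1) and $h(I)\subset I$, that pass writes $E>0.9$, and the orbit is absorbed.

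It remains to control the offset. In the lock window the clock has speed $\sigma^{-1/2}$. So the sine in \eqref{eq:kick} is $\sin2\pi t$, where $t$ is the current offset. Over one pass, $t$ therefore changes by $-a'\sin2\pi t+O(n^C\delta)$, up to smaller terms, with $a'$ comparable to $\eta\sqrt n$. Since $n^C\delta=o(\eta)$, the interval $|t|\leq1/10$ is mapped into its interior.
\end{proof}

We record two consequences of this proof, which hold for any $\mu$.
\begin{itemize}
\item[(P1)] If the two clocks cross the windows within $n^C\delta$ of each other, they act as a single clock.
\item[(P2)] Suppose that one clock crosses the windows while nothing is written, after $\Gamma_h$ has vanished for a time at least $n/2$. Then $R=O(e^{-n/2+C\sqrt n})$ throughout, so the crossing has a negligible effect.
\end{itemize}

A \emph{continuation} is a polynomial path of functions $\mathcal W$ and values of $\mu$, along which a trap varies continuously. We allow finitely many changes of trap that do not change its basin. By Lemma \ref{lemma:trap}, a polynomial path of programs is a continuation. A concatenation of polynomially many continuations, each made stationary near its ends, is again one.

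\subsection{Changing the word}

\begin{lemma}\label{lemma:word}
Suppose that two words of length at most $n^C$ satisfy \eqref{eq:range} and have the same sum in $\Zb[t]$. Then their standard programs are joined by a continuation.
\end{lemma}

\begin{proof}
We can translate and rescale the boxes, carrying their data along. Since $\square$ is two-dimensional, we can permute them by polynomially many such moves. We can add or remove a box on which $E=1$, and we can cut a box along a strip on which $E=1$. To remove or to cut, first interpolate the cutoff $\chi$, and then change $\omega(y)$ and $\tau(y)$ outside its support. Adding and joining are the reverse operations. We need two further moves.

\emph{Folding.} On a box we may interpolate linearly between two maps $Y$, with $E=1-\chi(Y)\chi_I(z)$, provided that the image of the boundary of the box avoids the support of $\chi$. Conditions (A1)--(A4) hold throughout. Two adjacent boxes with opposite letters join to form a box on which the first coordinate of $Y$ goes from $-2$ to $2$ and back. Interpolating this coordinate to the constant $-2$ cancels the two letters.

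\emph{Carrying.} We replace $\pm2^{i+1}t^m$ by two copies of $\pm2^it^m$. On its box, first raise $\kappa_1$ to $1$. Next, for $0\leq\lambda\leq1$, let the host make only $i+1-\lambda$ turns, and let the outputs read the $z$-coordinate of the image of $\zeta$ under the time-$\lambda$ map of $H$. They read the same value as before. Since $\kappa_1=1$, the host is overwritten in the copy window, and the proof of Lemma \ref{lemma:trap} applies unchanged. At $\lambda=1$ the box has $i$ turns and the output $Z=h(z)$.

Now write $E=1-\chi(Y)(1-E')$, and consider the open set
\[\mathcal T=\{E'>0.9\}\cup\bigl\{0.9<|Z|<1.1,\text{ and }(E'<0.1\text{ or }Z/|Z|\in\inte I^+\text{ or }Y\notin\square)\bigr\}\]
of triples $(Y,Z,E')$ with $0\leq E'\leq1$. Conditions (A2) and (A3) hold whenever $(Y,Z,E')\in\mathcal T$. Up to homotopy, $\mathcal T$ is obtained from $\Rb^2\times S^1$ by coning off the set where $Y\notin\square$ or $Z\in I^+$. So it is a $3$-sphere.

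Choose $E'=1$ near the boundary of the box and for $z\in I$. Our output is then a map from the box times $S^1$, modulo this set, to $\mathcal T$ modulo the convex set $\{E'=1\}$. It is a map of $3$-spheres of degree $\pm2$. So is the output of two adjacent standard boxes of the same sign. Fix a smooth homotopy between the two, once and for all, and rescale it to the box. After applying it, cut the box in two and lower $\kappa_1$ to $0$.

To pass from a word $\mathfrak a$ to a word $\mathfrak a'$ with the same sum, first create a cancelling pair for each letter of $\mathfrak a'$. It remains to remove a word with sum zero. For each delay, consider a letter with the smallest exponent $i$. By parity there is a second letter with this delay and this exponent. If some such letter has the opposite sign, cancel the two. Otherwise combine the two by the reverse of a carry. In that case a letter of the opposite sign and larger exponent must be present, so the largest exponent does not increase. Each step shortens the word. The total number of moves is polynomial.
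\end{proof}

\subsection{Multiplying by a factor}

A \emph{wall} is a parameter value at which we enlarge the trap and thereby enlarge the attractor.

\begin{lemma}\label{lemma:factor}
Let a word of length at most $n^C$ with sum $B$ satisfy \eqref{eq:range}, and let $c=\pm2^it^n$ have $2^i\leq\rho^n$. Its standard program is joined to the standard program of a word with sum $B+c-cB$ by a continuation, followed by one wall, followed by another continuation.
\end{lemma}

Note that $1-(B+c-cB)=(1-B)(1-c)$.

\begin{proof}
\emph{Step 1 (The wall).} Move all boxes into the left half of $\square$. Then change each $A_\nu$ so that its image is $[-2,0]\times[-2,2]$. An orbit of the trap now never reaches the write window with $y$ in the right half. So we may change the data there by linear interpolation. We install there a box $Q_c$, of size independent of $n$, with the standard outputs of the letter $c$. Its affine map $A_c$ has image $2\square$. Now enlarge the trap to include $Q''_c$. This is the wall.

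\emph{Step 2 (Folding).} Fold the box of each old letter $\ell$, so that the first coordinate of $Y$ runs between $-2$ and $2$ and also between $2$ and $0$. Cut it in two. One part is the standard box of $\ell$. The other is mapped onto $[0,2]\times[-2,2]$ by an affine map $A'$ of the opposite sign, and we call it a \emph{half box}.

A pass that starts in a half box ends in $Q'_c$, or else its orbit is absorbed. We call such a pass \emph{intermediate}. It remains to merge it with the pass that follows into a single pass for the letter $-\ell c$. Denote the two delays by $m'$ and $m''$, and the two numbers of turns by $i'$ and $i''$.

\emph{Step 3 (Merging).} We treat all half boxes at once. Each change below is a linear interpolation.

(i) Change $\chi$ on the half box so that it equals $1$ near $A'^{-1}(Q_c)$ and is supported in $A'^{-1}(\inte Q'_c)$. The orbits that acquire a nonzero flag from this change are absorbed by the end of their second pass. Replace the three boxes by the preimages of $Q_c,Q'_c,Q''_c$ under $A'$.

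From now on we count a return to the trap only after a pass that is not intermediate. This does not change the basin. In the intermediate pass, lower $E$ to $0$ and then lower $\kappa_2$ to $0$. An orbit with $z\in I$, or with $A'y\notin Q_c$, is still absorbed in its second pass. The second lock window corrects the clocks, the host and the offset. So the trap persists. The intermediate pass no longer reads the host, and it no longer acts on the host or on $\theta_2$ through $\kappa_2$.

(ii) The coordinates $\hat y$ and $\omega_2$ have no effect on the write or on clock 1. On the half box, change $\operatorname{enc}$ so that $\omega_2=\omega(m'+m'')$. Make the intermediate pass write the current values of $\hat y$, $\omega_2$ and $\tau_2$. Clock 2 now makes one revolution while clock 1 makes two. During the intermediate crossing of the windows, clock 2 lies in the support of $b$, because $m',m''\geq n$. At every other crossing the two clocks are within $n^C\delta$ of each other.

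(iii) Let $\mathsf w_{\rm fin}(\hat y,z)$ be the standard output of the merged word, in which the half box has the affine map $A_cA'$. We use the current function $\operatorname{enc}$ in it. Let $\mathsf w_{\rm mid}$ be the output of the intermediate pass. Change $\mathcal W$ to
\[g_w(\theta_1)\Bigl[g_h(\theta_2)\,(1,\mathsf w_{\rm fin})+(1-g_h(\theta_2))\,(1,\mathsf w_{\rm mid})\Bigr].\]
On the orbits of the trap the old and new outputs differ by $O(n^C\delta)$. Since $\operatorname{enc}$ is affine on each $Q''_\nu$, their convex combinations are still encoded correctly.

(iv) Transfer the host to clock 2. For $0\leq\lambda\leq1$, multiply all values written to $\tau_1$ by $1-\lambda$. Set $\tau_2=\lambda\tau(m,i)$, where $(m,i)$ belongs to the letter of the merged word. For a half box this is $(m'+m'',i'+i'')$. The number of turns made before each final write is unchanged. By \eqref{eq:speed}, we have $\tau_1+\tau_2\leq\alpha+o(1)$ throughout.

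(v) Change the two delays of clock 1 to $(m'+m'')/2$, keeping their sum fixed. They need not be integers, since the intermediate pass now has $\kappa_2=0$. Make the intermediate pass write the current value of $y$, which the final write no longer reads. Apart from the flag, $\mathsf w_{\rm mid}$ now writes the current memory, and it has $\kappa_1=\kappa_2=0$.

(vi) Multiply the term containing $\mathsf w_{\rm mid}$ by a factor that decreases from $1$ to $0$. The value of $u$ after amplification may now be anywhere in $[0,1]$, up to a negligible error. But $r-u\xi$, apart from its flag component, is negligible, and so are $\kappa_1$ and $\kappa_2$. The flag can only be pulled toward $0$. So the trap persists.

(vii) Change $\mathcal W$ to $g_w(\theta_2)(1,\mathsf w_{\rm fin})$, and then raise $\mu$ from $0$ to $1$. The trap persists by (P1) and (P2). Clock 1 now has no effect on the other coordinates, and it is brought to clock 2 in every lock window. So we may change $\operatorname{enc}$ to make $\omega_1=\omega_2$.

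The two clocks now run together at all times. Using (P1), transfer $\mu$, the host speed and the write back to clock 1, and let the write read $y$ in place of $\hat y$. This is the standard program of the merged word.
\end{proof}

\subsection{The path}

For $\sigma\in[n,n+1]$, start from the standard program of the binary word of $w_n$. For each letter $c$ of $U_n$, apply Lemma \ref{lemma:factor}. Then use Lemma \ref{lemma:word} to return to the binary word of the new product, with evenly spaced boxes. By Lemma \ref{lemma:product}, all words that occur have polynomial length and satisfy \eqref{eq:range}, and there are at most $Cn$ walls. So the whole path is polynomial. This defines $F_\sigma$ and its attractor for all large $\sigma$.

\section{Computing the entropy}\label{section:entropy}

\subsection{General results on entropy}

We use three standard facts. The entropy of an extension is at most the entropy of the factor plus the largest entropy of a fiber \cite[Theorem 17]{B}. The entropy of a smooth map on a compact invariant set is at most the dimension times $\log^+$ of the supremum of the norm of its derivative there. Finally, a sequence of monotone circle maps of degree $D$ has entropy at most $\log D$, and a sequence of monotone interval maps or of contractions has entropy zero.

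\subsection{The walls and the limit}

\begin{lemma}\label{lemma:wall}
At a wall of sufficiently large level $n$, every ergodic measure that is carried by the larger attractor and not by the smaller one has entropy at most $\log\rho$.
\end{lemma}

\begin{proof}
A typical orbit is never absorbed and uses only the letter $c=\pm2^it^n$. So it returns to the trap every $n$ steps. We study the return map of the flow to the section. Here $\mu=0$ and $|\theta_1|=1$.

The host is read only to compute $Z$ and $E$. Since $\chi_1(\kappa_1)=0$, neither $Z$ nor the flag affects the other coordinates. So the remaining coordinates of the memory and the register form a factor.

The return map of this factor has bounded derivative. Indeed, the time spent outside the windows enters only through the residue of the register, which is $O(e^{-n/2})$ together with its derivatives. The amplify window preserves the ratios of the coordinates of $R$. In the copy window, the old memory is multiplied by a negligible factor and the rest is replaced by $r/u$. So the return map is negligibly $C^1$-close to the map that writes $\operatorname{enc}(A_cy)$. The map $A_c$ is independent of $n$, and $\omega(y)$ and $\tau(y)$ are constant on $Q''_c$. Thus the factor has entropy at most a constant $C'$ per return.

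Over this factor, $\theta_2$ and the host coordinate $\phi$ are contracted. The coordinate $z$ is moved by $h^i$ followed by a circle diffeomorphism, which is a monotone map of degree $2^i$. Over these, the other host coordinates and the remaining register coordinates are contracted, and $e$ and the offset are moved by monotone maps. By Lemma \ref{lemma:product}(2), the entropy per step is at most
\[\frac{C'+i\log2}{n}\leq\log\rho+\frac{C'+\log C-\log n}{n}\leq\log\rho.\qedhere\]
\end{proof}

Let $F_\infty=\lim F_\sigma$. Let $L$ be the set of limits of sequences of points in the attractors, as $\sigma\to\infty$.

\begin{lemma}\label{lemma:limit}
Every ergodic measure of $F_\infty$ on $L$ has entropy at most $\log\rho$.
\end{lemma}

\begin{proof}
The map $F_\infty$ is the time-one map of \eqref{eq:field} with $\eta=0$. Apart from the sink, an ergodic measure has $e<0.7$. Its orbits are limits of orbit segments in the passes described in \S\ref{section:construction}. So on them $\omega_0=\omega_1=\omega_2=0$, and $\tau_1,\tau_2\geq0$, and $\tau_1+\tau_2\leq\alpha$ by \eqref{eq:speed}.

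A clock with positive weight in $\bar\theta$ lies on the unit circle. If both clocks have positive weight, then either they coincide or $R=0$, by (P1) and (P2). Hence these clocks are stationary, and the functions $\Gamma_j$ are constant.

Now $u$ satisfies an autonomous scalar equation, so it is constant almost everywhere. The same is then true, in turn, of each other coordinate of the register and of the memory. A clock of weight zero follows a gradient flow, so it is constant too.

Only the host can move. In every pass at most one of the three terms in its equation is nonzero at any time, up to errors that vanish in the limit. The second term is a linear contraction. The third acts only in the tube. Both have entropy zero. The first acts on the forward orbit of the tube with speed at most $\alpha$, and so has entropy at most $\alpha\log2=\log\rho$.
\end{proof}

\subsection{The drift}

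Fix a large $n$. Reparametrize $\sigma\in[n,\infty]$ by $s\in[0,1]$, so that $s$ is proportional to $1/\sigma$ near $0$ and $\sigma=n$ near $s=1$. We obtain a smooth family $F_s$. Extend it by $F_s=F_1$ for $s\geq1$. For $s\leq0$, compose $F_0$ with homotheties of $P$, starting from the identity, so that $F_s$ is a contraction for $s\leq-1$. Put $N=P\times[-2,2]$.

Let $2=s_0>s_1>s_2>\cdots\to0$, where $s_1,s_2,\dots$ are the walls and the changes of trap. If these are finite in number, add further points. Over $J_j=[s_{j+1},s_j]$, the traps determine an attractor $\mathcal A_j$ of the map $(x,s)\mapsto(F_sx,s)$. Over $s_j$ we have $\mathcal A_{j-1}\subset\mathcal A_j$.

Choose trapping regions $U_j\subset U_j^+$ for $\mathcal A_j$ in $P\times J_j$ with the following properties:
\begin{itemize}
\item $U_j^+$ is mapped into the interior of $U_j$;
\item $U_j^+$ lies within $1/(j+1)$ of $\mathcal A_j$;
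\item over $s_j$ we have $U_{j-1}^+\subset\inte U_j$.
\end{itemize}
To find them, take sublevel sets of a Lyapunov function for $\mathcal A_j$ \cite{C}. Choose the level first at the right end of each $J_j$, and then make it small enough at the left end. We may take $U_0=U\times[1,2]$ over $[1,2]$, where $U$ is a submanifold.

Let $\mathcal U$ be the union of the parts of the $U_j^+$ that lie over $(s_{j+1},s_j]$. Its closure is $\mathcal U\cup(L\times0)$. Let $\Omega^+$ be the union of the sets $\inte U_j$ over $(s_{j+1},s_j)$ and the sets $\inte U_{j-1}$ over $s_j$. Let $\Omega^-$ be the complement of $\overline{\mathcal U}$. These are disjoint open sets.

Every open set is the positivity set of a smooth nonnegative function, which can be taken as small as we wish. So there is a smooth function $\psi$ on $N$ that is positive on $\Omega^+$, negative on $\Omega^-$, and zero elsewhere. We modify it at the two ends. Near and below $s=-1$, we give it the sign of $-1-s$. Over $s\geq3/2$ we make it negative for $s>7/4$, keeping it positive on $\inte U$ for $s<7/4$. Put
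\[G(x,s)=(F_s(x),\,s+\psi(x,s)),\qquad V=U\times[3/2,2].\]

We take $\psi$ so small in $C^1$ that $G$ embeds $N$ in its interior and $s\mapsto s+\psi(x,s)$ is increasing. We also take it so small over each $J_j$ that the strict trapping inclusions above survive the displacement by $\psi$. After enlarging $U$ slightly if necessary, $V$ is a trapping region.

\begin{proof}[Proof of Theorem \ref{theorem:model}(1)]
We first check that $\mathcal U$ is forward invariant. Away from the outer end, $\psi\geq0$ on $\mathcal U$. Let $(x,s)\in U_j^+$ with $s\in(s_{j+1},s_j]$. If $s+\psi\leq s_j$, its image lies in $\inte U_j$. Otherwise $\psi(x,s_j)>0$, by monotonicity. Then $(x,s_j)\in U_{j-1}$, and the image lies in $\inte U_{j-1}$.

Hence an ergodic measure not carried by $V$ is carried by $\mathcal U$, or by the part of its complement with $s\geq-1$, or by $\{s\leq-1\}$. In each case $\psi$ has one sign on its orbits. Since the integral of $\psi$ is zero, $\psi$ vanishes almost everywhere.

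Outside $\mathcal U$, the measure is therefore carried by $L\times0$ or by the fixed point over $s=-1$. Lemma \ref{lemma:limit} applies to the first case, and the second has entropy zero. Inside $\mathcal U$, its orbits lie in the interiors of the $U_j$. There $\psi$ vanishes only over some $s_j$ and outside $\inte U_{j-1}$. The measure is then $F_{s_j}$-invariant and is carried by $\mathcal A_j\smallsetminus\mathcal A_{j-1}$. So $s_j$ is a wall, and Lemma \ref{lemma:wall} applies.
\end{proof}

\subsection{The homotopy type of the model}

We use the following theorem of Robbin and Salamon \cite{RS}. An \emph{index pair} for an isolated invariant set $\Lambda$ is a compact pair $(\mathcal N,\mathcal N^-)$ such that the closure of $\mathcal N\smallsetminus\mathcal N^-$ isolates $\Lambda$, the set $\mathcal N^-$ misses $\Lambda$, and the induced self-map of $\mathcal N/\mathcal N^-$ is continuous. Points that leave $\mathcal N$ are sent to the base point. The induced maps of any two index pairs are shift equivalent. In particular there is a map between the two quotients that commutes with the induced maps and is an isomorphism on direct limits of homology.

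\begin{proof}[Proof of Theorem \ref{theorem:model}(2)]
The map $G|_V$ is homotopic to $F_1\times\mathrm{id}$, and $F_1$ runs the standard program of the binary word of $w_n$. Let $\Lambda$ be the set of complete orbits in $U$ that are never absorbed. If $U_*$ is a small trapping ball around the sink, then $(U,U_*)$ is an index pair for $\Lambda$.

Here is a second index pair. Let $B_\nu$ be the part of $\overline O$ where $y\in Q_\nu$ and $z\notin\inte I$, thickened slightly in the modes. It is the product of the $3$-cube $Q_\nu\times(S^1\smallsetminus\inte I)$ with a ball. Let $B_\nu^-$ be the product of the boundary of the cube with this ball. The sets $F_1^l(B_\nu)$, for $0\leq l<m_\nu$, are disjoint. Let $\mathcal N$ be their union, and let $\mathcal N^-$ be the union of the sets $F_1^l(B_\nu^-)$.

By the proof of Lemma \ref{lemma:trap}, the points of $B_\nu^-$ are absorbed in one pass. Moreover, $F_1^{m_\nu}(B_\nu)$ meets the boundary of $B_{\nu'}$ only in $B_{\nu'}^-$. So $(\mathcal N,\mathcal N^-)$ is an index pair for $\Lambda$.

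Its quotient is homotopy equivalent to a wedge of $3$-spheres, indexed by the pairs $(\nu,l)$. On the cubes, the return map is homotopic to the product of $A_\nu$ with a circle map of degree $2^{i_\nu}$. So it has degree $\beta_\nu=\pm2^{i_\nu}$ onto each $B_{\nu'}$, and the induced map has matrix $A_{w_n}$.

The theorem of Robbin and Salamon now gives the required map
\[a:V\to U\to U/U_*\to\mathcal N/\mathcal N^-\simeq\textstyle\bigvee S^3.\]
The direct limit of $\tilde H_0(U)$ vanishes, so every component of $U$ is eventually mapped into the one containing the sink. We discard the other components, and $V$ is then connected.
\end{proof}

This completes the proof of Theorem \ref{theorem:model}, and hence that of Theorem \ref{theorem:main}.

\end{document}
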